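\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\nbr}{\mathsf{nbr}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\operatorname{poly}}

\title{Nearly Linear Welfare Separations between Notions of Selfishness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how much welfare a deterministic auction with polynomial communication can guarantee when it sells $B$ copies of each of $m$ items to bidders with arbitrary monotone valuations. We compare three requirements on the protocol: following it is (a) an ex-post equilibrium, (b) a dominant strategy when bidders talk to the auctioneer over private channels, or (c) a dominant strategy when all messages are public.

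We show that (c) can be worse than (a) and (b) by a factor nearly linear in $m$. For $\log m\le B\le\poly(m)$, the best approximation ratio under (c) is $\Theta(m/\log m)$, the same as with one copy of each item. Under (b), and hence under (a), the ratio is $O(\log m)$. The gap is within a logarithmic factor of the largest possible, and it is already polynomial for $B=3$. This shows that private channels add power to dominant-strategy auctions, a question left open by [Dobzinski, Ron and Vondr\'ak, 2022]. The largest approximation gap previously known between (a) and (c) was about $m^{1/7}$ [Qiu, 2026].
\end{abstract}

\section{Introduction}

An auctioneer holds $B$ copies of each of $m$ items. Each of $n$ bidders has a private monotone valuation over sets of items and wants at most one copy of each. The auctioneer would like an allocation of nearly maximum welfare. A valuation takes exponentially many bits to write down, so she has to find this allocation through a short conversation with the bidders.

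The bidders will follow her protocol only if doing so serves their interests, and there is more than one way to promise this. A mechanism is \emph{ex-post incentive compatible} (EPIC) if honest play is a best response to honest play by the others, whatever their valuations. It is \emph{dominant-strategy incentive compatible} (DSIC) if honest play is a best response to any strategies of the others. The second promise depends on who hears what, since an opponent can only retaliate against a message that he can detect. In the \emph{private-channel} model the auctioneer decides what each bidder learns. In the \emph{blackboard} model every message becomes public. Write $\alpha^{EPIC}$, $\alpha^{priv}$ and $\alpha^{pub}$ for the best approximation ratios of deterministic mechanisms with polynomial communication that are, respectively, EPIC, DSIC with private channels, and DSIC on a blackboard. By definition, $\alpha^{EPIC}\le\alpha^{priv}\le\alpha^{pub}$.

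Rubinstein, Saxena, Thomas, Weinberg and Zhao~\cite{RSTWZ21} showed that dominant strategies can cost exponentially more communication than an ex-post equilibrium when a particular function has to be implemented exactly. An auction designer is free to change the function, so for her the relevant question is: \emph{how much welfare does the stronger promise cost, and does the answer depend on whether bids are kept secret?} Our main result is that, on a blackboard, dominant strategies can cost nearly all of the welfare, and that secrecy recovers it up to a logarithmic factor.

\begin{theorem*}[See Theorems~\ref{thm:private}, \ref{thm:public} and \ref{thm:mir}]
Let $\log m\le B\le\poly(m)$, and let $n$ be a sufficiently large polynomial in $m$. Then
\[
\alpha^{EPIC}\le\alpha^{priv}=O(\log m),\qquad\qquad \alpha^{pub}=\Theta(m/\log m).
\]
A DSIC blackboard mechanism needs $2^{\Omega(m/\log m)}$ bits to achieve ratio $O(\log m)$.
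\end{theorem*}

Since $\alpha^{pub}=O(m/\log m)$ and no ratio is below $1$, the gap could be larger by at most a factor $O(\log m)$. The lower bound holds for every supply. For example, when $B=3$ we get $\alpha^{priv}=O(\sqrt m)$ and $\alpha^{pub}=\Omega(m/\log^{4/3}m)$. As in earlier lower bounds for DSIC auctions, mechanisms are individually rational and never pay the bidders, and values range over exponentially many scales.

\subsection{Context and Related Work}

Fadel and Segal~\cite{FS09} initiated the study of the communication needed to provide incentives. Exponential separations between computing a function and implementing it in ex-post equilibrium appear in~\cite{DR21,RSTWZ21}. The paper~\cite{RSTWZ21} also separates EPIC from DSIC, even with private channels. Its argument lets one player react to a message that the other was forced to reveal, and all of our uses of dominance are of this kind.

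Dobzinski, Ron and Vondr\'ak~\cite{DRV22} carried the question over to approximation, in the blackboard model with $B=1$. They ruled out ratio $m^{1-\varepsilon}$ for monotone valuations, by a reduction to the simultaneous protocols of~\cite{DNO14}. Qiu~\cite{Qiu26} sharpened this to $\Omega(m/\gamma)$ for $2^\gamma$ bits, which matches the mechanism of~\cite{QW24}. He also proved a bound of $\Omega((m/\gamma)^{1/7})$ for gross substitutes, where an EPIC mechanism attains the optimum. We borrow from these papers the use of many scales, the special item, the hidden useful bundle, and the idea of doubling its value. Their proofs analyze the first round in which some bidder speaks informatively. That approach depends on having a single copy of each item (Section~\ref{sec:attempts}).

For larger supply, Bartal, Gonen and Nisan~\cite{BGN03} gave a deterministic EPIC mechanism with ratio $O(Bm^{1/(B-2)})$. It uses prices that grow exponentially with the number of copies sold, starting from a level set by the other bidders. The authors of~\cite{DRV22} remark that this mechanism can be made DSIC with private channels but not on a blackboard, and they leave the private-channel model for future work. Their remark concerns one mechanism. It does not exclude a different blackboard mechanism with the same guarantee, and our lower bound does. Our upper bound is a version of the mechanism of~\cite{BGN03}, arranged so that dominance can be checked directly. The main contribution of this paper is the lower bound.

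We do not separate $\alpha^{priv}$ from $\alpha^{EPIC}$. Nor do we address the gap between EPIC mechanisms and protocols without incentives, for which see~\cite{Dob16,AKSW20,RTWZ24}.

\subsection{Summary and Roadmap}

Section~\ref{sec:private} gives the private-channel mechanism. Section~\ref{sec:public} proves that no DSIC blackboard mechanism comes close to it, however the supply is used. Appendix~\ref{app:mir} shows that the lower bound is tight.

\section{Preliminaries}

Let $M$ be the set of $m$ items. An \emph{allocation} gives each bidder $i$ a bundle $S_i\subseteq M$ so that no item lies in more than $B$ bundles. In particular, \emph{at most $Bm$ bidders receive a nonempty bundle}. The \emph{type} of bidder $i$ is a monotone valuation $v_i$ with $v_i(\emptyset)=0$, and his utility for bundle $S$ at payment $p$ is $v_i(S)-p$. Values are floating-point numbers $a\cdot 2^e$ with integers $0\le a,e<2^m$, so each takes $2m$ bits. A similar convention is used in~\cite{Qiu26}. Logarithms are in base $2$.

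A \emph{mechanism} is a finite extensive form game with perfect recall, whose leaves are labeled by allocations and payments, together with a \emph{truthful strategy} for every type of every bidder. Its \emph{communication cost} is the maximum number of bits that the bidders send along a path. It is DSIC if, for every bidder and type, the truthful strategy is a best response to every profile of strategies of the others. It is EPIC if this holds against truthful strategies of the others. Thus DSIC implies EPIC. Arbitrary information sets are allowed, as in~\cite{RSTWZ21}, and this is what we mean by private channels.

A \emph{blackboard mechanism}~\cite{DRV22} is the following special case. There is a rooted tree, and all bidders know the current node. At an internal node the bidders send messages simultaneously, each from an alphabet that depends on the node and may have size one. Different tuples of messages lead to different children. We contract nodes with a single child. If the communication cost is $C$, then the depth is at most $C$ and every alphabet has size at most $2^C$. A type of bidder $i$ \emph{reaches} a node $u$ if its truthful strategy agrees with the messages of $i$ on the path to $u$. A profile of types passes through $u$ exactly when each of its types reaches $u$.

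The \emph{outcome} of a profile of types is the leaf at which truthful play ends. A mechanism has \emph{ratio} $\alpha$ if the welfare $\sum_i v_i(S_i)$ of the outcome is always at least $\OPT/\alpha$. As in~\cite{Qiu26}, all mechanisms are deterministic, and in the outcome of every profile all payments and all utilities are nonnegative. We will use two consequences. A bidder pays at most his value, and a bidder with positive utility has a nonempty bundle.

\section{A Logarithmic Approximation with Private Channels}\label{sec:private}

Prices that grow exponentially work well once the auctioneer knows the order of magnitude of the largest value. She can collect this information in sealed bids. The difficulty is to use it without revealing it through her later questions. We avoid this by simulating one sale for every order of magnitude. Each bidder takes part only in the few sales that are close to his own value.

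\paragraph{The mechanism.}
Let $B\ge 2$ and $\tau=(8Bm)^{1/(B-1)}$. The \emph{scale} of a valuation $v$ is the least power of two that is at least $v(M)$, or $0$ if $v(M)=0$. For each power of two $\sigma\ge1$ there is a simulated \emph{sale $\sigma$}. In this sale, an item that has been reserved $d$ times has price $\sigma\tau^d/(8Bm)$, and it is \emph{available} if $d<B-1$.
\begin{enumerate}
\item Every bidder $i$ secretly reports a scale $s_i$. The \emph{head} of sale $\sigma$ is the first bidder, if there is one, who reported $\sigma$.
\item The bidders act in the order $1,\ldots,n$. Bidder $i$ takes part in every sale $\sigma$ with $s_i\le\sigma\le 8Bm\,s_i$ of which he is not the head. He is shown the current state of these sales and nothing else, and he reserves a bundle of available items in each.
\item Let $\sigma^*=\max_i s_i$. If $\sigma^*=0$, nothing is allocated. Otherwise the head of sale $\sigma^*$ is the \emph{leader}. Every other bidder receives his reservation in sale $\sigma^*$, if he made one, and pays the prices he was shown for it.
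\item Let $\sigma'$ be the largest scale reported by a bidder other than the leader. The leader either buys $M$ for $\sigma'$, or, if $\sigma'>0$, buys a bundle that was available in sale $\sigma'$ at his turn, at the prices of that moment.
\end{enumerate}
The truthful strategy reports the true scale and always picks a bundle of maximum utility. Step~3 uses at most $B-1$ copies of each item and Step~4 uses at most one, so the allocation is feasible however the bidders behave.

\begin{theorem}\label{thm:private}
The mechanism above is DSIC, has communication cost $O(nm\log(Bm))$, and has ratio $10B(\tau-1)$. This ratio is $O(Bm^{1/(B-1)})$ for all $B\ge2$, and it is $O(\log(Bm))$ when $B\ge\log m$.
\end{theorem}

\begin{proof}
A scale takes $O(m)$ bits, and each bidder names $O(\log(Bm))$ bundles. This gives the communication bound.

To prove dominance, fix a bidder $i$ and arbitrary strategies of the others. The number $\sigma_i=\max_{j\ne i}s_j$ does not depend on the actions of $i$. What a bidder $j$ sees in Step~2 is determined by $s_j$ and the actions of bidders $1,\ldots,j-1$. By induction on $j$, the state of every sale at the turn of $i$ also does not depend on the actions of $i$. So $i$ faces a fixed menu. It contains the empty bundle at price $0$, the bundle $M$ at price $\sigma_i$, and, if $\sigma_i>0$, every bundle available in sale $\sigma_i$ at his turn, at its price in that sale.

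Whatever $i$ does, he ends with an option from this menu, because $\sigma_i=\sigma'$ if he is the leader and $\sigma_i=\sigma^*$ otherwise. If he is truthful and is the leader, he picks his best option. If he is truthful and is not the leader, then $v_i(M)\le s_i\le\sigma_i$, so buying $M$ for $\sigma_i$ is no better than buying nothing. He then either picks his best bundle in sale $\sigma_i$, or does not take part in it. In the latter case either $v_i(M)=0$ or every item costs more than $v_i(M)$. So he always obtains his best option.

To bound the welfare, assume $\sigma^*>0$ and put $\beta=B(\tau-1)$. Note that $\beta\ge B\ln\tau\ge 1$. Let $U$ and $R$ be the total utility and the total payment of the bidders other than the leader. Let $(O_i)$ be an optimal allocation among these bidders, with welfare $\OPT'$. Let $p_e$ be the final price of item $e$ in sale $\sigma^*$. Prices only rise, and an unavailable item has price $\sigma^*\ge v_i(M)$. Hence each of these bidders has utility at least $v_i(O_i)-\sum_{e\in O_i}p_e$. Summing the geometric series of the prices paid for each item gives $\sum_e p_e=(\tau-1)R+\sigma^*/(8B)$. Therefore
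\[
\OPT'\le U+B\sum_e p_e\le\beta(U+R)+\sigma^*/8,
\qquad\text{and}\qquad \OPT\le\OPT'+\sigma^*.
\]
If $\sigma'\le\sigma^*/4$, the option of buying $M$ gives the leader utility at least $\sigma^*/4$. Then $\OPT\le\beta(U+R)+9\sigma^*/8$ is at most $10\beta$ times the welfare. Otherwise $\sigma'\ge\sigma^*/2$, so $\OPT'\ge\sigma^*/4$. Then $\OPT'\le2\beta(U+R)$ and $\OPT\le5\,\OPT'\le10\beta(U+R)$.

Finally, $(8B)^{1/(B-1)}\le16$ for all $B\ge2$. When $B\ge\log m$ we have $\ln\tau=O(1)$, so $\beta=O(B\ln\tau)=O(\log(Bm))$.
\end{proof}

\paragraph{Discussion.}
The proof of dominance needs only one thing to stay secret: no bidder may learn the scale of a bidder who comes after him. The reservations could be announced as they are made. The next section shows that hiding this one number per bidder is worth a factor of $\Omega(m/\log^2m)$ in welfare.

\section{A Nearly Linear Lower Bound on the Blackboard}\label{sec:public}

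In this section we prove our main theorem.

\begin{theorem}\label{thm:public}
There is an absolute constant $c>0$ such that the following holds for all $m\ge2$, $B\ge1$ and $n\ge400(Bm)^4$. Every DSIC blackboard mechanism with communication cost $C$ has ratio at least
\[
\frac{c\,m}{\big(\log(C+Bm)\big)^{1+1/B}}.
\]
\end{theorem}

When $B\ge\log m$ the exponent $1/B$ affects only the constant, so ratio $\alpha$ requires $C+Bm\ge2^{\Omega(m/\alpha)}$.

\subsection{Building Up to Our Construction}\label{sec:attempts}

We begin informally, with two attempts to move the mechanism of Section~\ref{sec:private} to a blackboard. The lower bound will show that every mechanism fails in one of these two ways.

\subsubsection{Attempt One}

Suppose the scales are announced in public. A bidder who acts before Alice can now decide to reserve her favorite items exactly when she announces her true scale. Against this opponent she gains by announcing a different one.

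More generally, suppose Alice could have obtained positive utility after sending some other message. Then her truthful message must \emph{secure} her positive utility against everything the others can still do. At most $Bm$ bidders can be secured at once. So if many bidders reveal their scales in the same round, the mechanism must decide in that round which of them it might serve. It has to do so from short simultaneous messages, and we will show that it cannot choose well.

\subsubsection{Attempt Two}

The auctioneer can instead question the bidders one at a time, and use her supply to pay for what she learns. She runs a single sale. Each bidder may also buy a copy of $M$ for twice the current estimate of the scale, and if he does, the estimate goes up. Every purchase is final, so truthful play is dominant.

This attempt explains why the arguments for $B=1$ do not extend. With one copy, a single secured bidder may already stand in the way of a much larger bidder, so the first informative round yields a contradiction. With spare copies, securing a few bidders is harmless. The attempt fails only after many increases of scale, when the supply runs out. Our proof therefore follows the protocol through many rounds and collects secured bidders one by one.

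\subsection{Construction and Intuition}\label{sec:construction}

\paragraph{Parameters.}
Fix a DSIC blackboard mechanism $\M$ with communication cost $C$ and ratio $\alpha\ge 1$. By giving any additional bidders the zero valuation, we may assume $n=400(Bm)^4$. Let $t$ be the least multiple of $4$ with $2^t\ge128(C+Bm)$, and put
\[
\kappa=2^{26},\qquad k=\kappa t,\qquad q=\Big\lfloor\frac{m-1}{k}\Big\rfloor,\qquad h=\Big\lfloor\frac{Bq}{100\,t^{1/B}}\Big\rfloor,
\]
\[
\delta=\frac1{4Bm},\qquad N=320(Bm)^3,\qquad \rho=2^{5t},\qquad L=3C+4.
\]
Note that $\rho>nm\ge2n$ and $h\le Bm$. We assume
\begin{equation}\label{eq:assume}
\alpha<\frac{h}{9\kappa B}
\end{equation}
and derive a contradiction. This proves Theorem~\ref{thm:public}, because $t=O(\log(C+Bm))$ and $\alpha\ge1$. Under~\eqref{eq:assume} we have $h\ge1$, $q\ge1$ and $\alpha\le m$.

\paragraph{Items and types.}
We use a \emph{special item} $\dagger$ and a grid $[k]\times[q]$ of other items, with $k$ rows and $q$ columns. Any remaining items are worthless. A \emph{word} $x\in[q]^k$ selects one item from each row. Let $\Pc$ be the family of all sets of $t$ rows. For $P\in\Pc$, write $x_P=\{(r,x_r):r\in P\}$.

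A \emph{pattern} is a pair $\omega=(x,y)$, where $x$ is a word and $y\in\{0,1,2\}^{\Pc}$. It defines the valuation
\[
w_\omega(S)=\begin{cases}2,&\text{if }\dagger\in S,\\ \max\big(\{0\}\cup\{y_P: x_P\subseteq S\}\big),&\text{otherwise.}\end{cases}
\]
There is one more pattern, written $*$, for which $w_*(S)=2$ if $\dagger\in S$ and $w_*(S)=0$ otherwise. For $1\le j\le L$, the type with pattern $\omega$ and \emph{level} $j$ is $\rho^jw_\omega$. Its nonzero values are powers of two with exponent at most $5tL+1\le2^{2t}<2^m$, so it is a legal valuation.

For a set $F$ of $2t$ rows, define its \emph{neighbors} by
\[
\nbr(F)=\{P\in\Pc:|P\cap F|\ge3t/4\}.
\]
The number $K=|\nbr(F)|$ does not depend on $F$. Let $\nu$ be the distribution of $y$ in which the coordinates are independent, and each equals $1$ with probability $1/(4K)$, equals $2$ with probability $1/(4K)$, and equals $0$ otherwise. Let $\mu$ be the distribution of $(x,y)$ in which $x$ is uniform and $y\sim\nu$ is independent of $x$. The pattern $*$ has measure zero.

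\paragraph{High level intuition.}
In a hard instance, the words of all the relevant bidders agree outside some set $F$ of rows, and are spread out on most rows of $F$. The items they share form a small \emph{core}. Every bundle $x_P$ with $P\notin\nbr(F)$ uses a constant fraction of the core, so only $O(B)$ such bundles can be allocated. On the other hand, about $Bq$ bundles $x_P$ with $P\subseteq F$ fit together.

A bidder cannot tell from his own type which set $F$ matters. His short message therefore leaves open whether he values any bundle that avoids the core. After the mechanism has chosen which bidders to secure, we will arrange that exactly the other bidders value such a bundle.

\subsection{Technical Considerations and Difficulties}

Two issues prevent this intuition from being a proof.
\begin{enumerate}
\item[(i)] A mechanism need not ask all types for their scale at the same time. It may ask only those with certain patterns, learn the core from them, and question the rest later. We allow ourselves to discard a set of patterns of measure $\delta$ in each round in which we gain a secured bidder. In return, we must find a hard instance inside \emph{arbitrary} sets of patterns of measure $\delta$. Such sets may force some rows to take particular values. Lemma~\ref{lem:teams} moves these rows into the core.
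\item[(ii)] A bidder who pays exactly his value is served without being secured. This is why $y$ takes two nonzero values. If a bundle can be bought by a type that values it at $1$, then it gives positive utility to a type that sends the same message and values it at $2$.
\end{enumerate}

\subsection{Proof of the Lower Bound}

We first record three consequences of incentive compatibility. The first is the standard argument with a contingent strategy~\cite{RSTWZ21,DRV22}. It is the only step that needs more than EPIC.

\begin{lemma}\label{lem:contingent}
Let $a$ and $b$ be types of bidder $i$ that reach a node $u$ and send different messages there. Let $v_{-i}$ and $v'_{-i}$ be profiles of the other bidders that reach $u$ and send the same messages there. Then the utility of $a$ for the outcome of $(a,v_{-i})$ is at least its utility for the outcome of $(b,v'_{-i})$.
\end{lemma}

\begin{proof}
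Let $u'$ be the child of $u$ through which $(b,v'_{-i})$ passes. Let the other bidders play according to $v'_{-i}$ in the subtree rooted at $u'$, and according to $v_{-i}$ everywhere else. Against these strategies, the truthful strategy of $a$ leads to the outcome of $(a,v_{-i})$, and that of $b$ leads to the outcome of $(b,v'_{-i})$. The first strategy is dominant for $a$.
\end{proof}

\begin{lemma}\label{lem:scaling}
Fix $v_{-i}$ and a pattern $\omega$. Suppose that against $v_{-i}$ some type of bidder $i$ pays $p$ and receives a bundle $S$ with $w_\omega(S)=2$. If $j\le j'$, then the type $\rho^jw_\omega$ has utility at least $2\rho^j-p$ for the outcome of $(\rho^{j'}w_\omega,v_{-i})$.
\end{lemma}

\begin{proof}
Suppose $\rho^{j'}w_\omega$ receives $S'$ and pays $p'$. It does not prefer $S$ at price $p$, and $w_\omega(S')\le2$. Hence $p-p'\ge\rho^{j'}(2-w_\omega(S'))\ge\rho^j(2-w_\omega(S'))$, which rearranges to the claim.
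\end{proof}

\begin{lemma}\label{lem:special}
Suppose all types in $v_{-i}$ have level at most $\ell$. If $j\ge\ell+1$, then against $v_{-i}$ the type $\rho^jw_*$ receives $\dagger$ and pays at most $2\rho^{\ell+1}$.
\end{lemma}

\begin{proof}
If it did not receive $\dagger$, the welfare would be at most $2n\rho^\ell<2\rho^j/m\le\OPT/\alpha$. The type $\rho^{\ell+1}w_*$ pays at most its value $2\rho^{\ell+1}$. The type $\rho^jw_*$ could imitate it, so it pays no more.
\end{proof}

We next describe the state that we maintain while walking down the tree.

\begin{definition}[Configurations]
A \emph{configuration} consists of a node $u$, a level $\ell\le L-2$, and a partition of the bidders into \emph{active} and \emph{retired} ones, with the following data.
\begin{itemize}
\item Each active bidder $i$ has a set $\Omega_i$ of patterns that contains $*$. For all $\omega\in\Omega_i$ and $\ell\le j\le L$, his type $\rho^jw_\omega$ reaches $u$.
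\item Each retired bidder has one fixed type, which reaches $u$ and has level less than $\ell$.
\end{itemize}
A retired bidder is \emph{secured} if he receives a nonempty bundle in every profile that passes through $u$ and in which he has his fixed type.
\end{definition}

A configuration has at most $Bm$ secured bidders, since some profile through $u$ gives all retired bidders their fixed types.

\begin{definition}[Restless, deviant and calm bidders]
Fix a configuration at an internal node $u$ and an active bidder $i$. A pattern $\omega\in\Omega_i$ is \emph{steady} if the types $\rho^jw_\omega$ for $\ell\le j\le L$ all send the same message at $u$. Bidder $i$ is
\begin{itemize}
\item \emph{restless} if the patterns of $\Omega_i$ that are not steady have measure at least $\delta$;
\item \emph{deviant} if he is not restless, and the message of some steady pattern differs from the message of $\rho^jw_*$ for some $j\ge\ell+1$;
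\item \emph{calm} otherwise.
\end{itemize}
\end{definition}

Our plan is to show that all but a few active bidders are calm. Deviant bidders are easy to count.

\begin{lemma}\label{lem:deviant}
At most $Bm$ bidders are deviant.
\end{lemma}

\begin{proof}
Otherwise choose $Bm+1$ deviant bidders. For each of them choose a steady pattern $\omega_i$ and a level $j_i\ge\ell+1$ as in the definition. We define two profiles. The chosen bidders have types $\rho^{\ell+2}w_{\omega_i}$ in $v$ and types $\rho^\ell w_{\omega_i}$ in $v'$. In both profiles, the other active bidders have type $\rho^\ell w_*$ and the retired bidders have their fixed types. Both profiles pass through $u$, and by steadiness they send the same messages there.

Let $i$ be a chosen bidder. By Lemma~\ref{lem:special}, the type $\rho^{j_i}w_*$ receives $\dagger$ against $v'_{-i}$ and pays at most $2\rho^{\ell+1}$. The type $v_i$ has positive utility for this outcome, and it sends a different message from $\rho^{j_i}w_*$ at $u$. By Lemma~\ref{lem:contingent}, bidder $i$ has positive utility in the outcome of $v$. So $Bm+1$ bidders receive nonempty bundles, which is impossible.
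\end{proof}

To count restless bidders we need two combinatorial lemmas. The first says that a large set of vectors $y$ leaves the neighbors of most sets $F$ undetermined. It plays the role of the shattering argument in~\cite{RSTWZ21}.

\begin{definition}[Shattered sets]
A set $Z\subseteq\{0,1,2\}^{\Pc}$ \emph{shatters} a set $F$ of $2t$ rows if every function $\nbr(F)\to\{0,1,2\}$ with at most one nonzero value is the restriction of some $y\in Z$.
\end{definition}

\begin{lemma}\label{lem:shatter}
If $\nu(Z)\ge\eta:=\delta\,2^{-C-1}$, then $Z$ shatters at least half of all sets of $2t$ rows.
\end{lemma}

\begin{proof}
Let $F_1,\ldots,F_s$ be a maximal family of unshattered sets whose pairwise intersections have size less than $t/2$. A common neighbor of two sets has at least $t/2$ rows in their intersection. So the families $\nbr(F_1),\ldots,\nbr(F_s)$ are pairwise disjoint.

On each of these families, $Z$ misses some function with at most one nonzero value. Under $\nu$ such a function has probability at least $\frac1{4K}(1-\frac1{2K})^K\ge\frac1{8K}$. By independence, $\eta\le(1-\frac1{8K})^s$, so $s\le8K\ln(1/\eta)$.

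By maximality, every unshattered set shares at least $t/2$ rows with one of $F_1,\ldots,F_s$. Let $\theta$ be the probability that a uniformly random set of $2t$ rows shares at least $t/2$ rows with a fixed one. We have
\[
\theta\le\binom{2t}{t/2}\Big(\frac{2t}{k}\Big)^{t/2}\le4^t\Big(\frac2\kappa\Big)^{t/2},
\qquad
K\le\binom{2t}{3t/4}\binom{k}{t/4}\le4^t(4e\kappa)^{t/4}.
\]
Thus $K\theta\le(2^{20}e/\kappa)^{t/4}\le2^{-t}$. Also $\ln(1/\eta)\le C+\ln(8Bm)\le8(C+Bm)$. The fraction of unshattered sets is therefore at most $s\theta\le64(C+Bm)2^{-t}\le1/2$.
\end{proof}

The second lemma finds a core, together with many bundles that fit together, inside any dense family of words. Its proof repeatedly fixes a coordinate that is too predictable, a device familiar from~\cite{GLMWZ16,ALWZ21}.

\begin{lemma}\label{lem:teams}
Let $I$ be a set of $N$ bidders, let $F$ be a set of $2t$ rows, and let $\A\subseteq I\times[q]^k$ satisfy $|\A|\ge\frac\delta4Nq^k$. Then there are a set $P\subseteq F$ of $t$ rows and $Bm+1$ \emph{teams}, each consisting of $h$ pairs $(i,x)\in\A$, such that:
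\begin{enumerate}
\item no bidder occurs twice, within a team or across teams;
\item all the words in all the teams agree on the rows outside $F$;
\item within each team, no item lies in more than $B$ of the bundles $x_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $T$ of rows and $\xi\in[q]^T$, let $\A(T,\xi)$ consist of the pairs in $\A$ whose word agrees with $\xi$ on $T$. Define its weight by $W=|\A(T,\xi)|/q^{k-|T|}$, and note that $W\le N$. Start with $T=[k]\setminus F$. By averaging, we can choose $\xi$ with $W\ge\delta N/4$.

While there are a row $r\notin T$ and a column $j$ such that $x_r=j$ for more than a $2/q$ fraction of $\A(T,\xi)$, add $r$ to $T$ and set $\xi_r=j$. Each addition more than doubles $W$, so there are at most $\log(4/\delta)=\log(16Bm)\le t$ additions. At the end, at least $t$ rows of $F$ lie outside $T$. Let $P$ consist of $t$ of them.

Now let $(i,x)$ be uniform in the final set $\A(T,\xi)$. Any given item lies in $x_P$ with probability at most $2/q$. Any given bidder equals $i$ with probability at most $1/W\le4/(\delta N)=1/(20(Bm)^2)$.

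We build the teams one at a time. For the next team, draw $4h$ independent pairs from $\A(T,\xi)$. Discard a draw if its bidder occurs in an earlier team or in another draw. For a given draw, this has probability at most $(Bmh+4h)/(20(Bm)^2)\le1/4$. Also discard a draw if some item of its bundle $x_P$ lies in the bundles of at least $B$ other draws. This has probability at most
\[
t\binom{4h}{B}\Big(\frac2q\Big)^B\le t\Big(\frac{8eh}{Bq}\Big)^B\le t\Big(\frac1{4t^{1/B}}\Big)^B\le\frac14.
\]
In expectation at least $2h$ draws survive. So for some choice of the draws at least $h$ survive, and any $h$ survivors form the next team.
\end{proof}

We can now carry out the argument sketched in Section~\ref{sec:construction}.

\begin{lemma}\label{lem:restless}
Fewer than $N$ bidders are restless.
\end{lemma}

\begin{proof}
Suppose that $I$ is a set of $N$ restless bidders, and write $\lambda=\rho^\ell$.

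\emph{Fixing the messages.} Call a word $x$ \emph{good} for $i\in I$ if the vectors $y$ for which $(x,y)$ lies in $\Omega_i$ and is not steady have $\nu$-measure at least $\delta/2$. Since $i$ is restless, at least a $\delta/2$ fraction of the words are good for him. For each good $x$, partition these vectors according to the message that $\lambda w_{(x,y)}$ sends at $u$, and let $Z_{i,x}$ be a part of largest measure. Then $\nu(Z_{i,x})\ge\delta2^{-C-1}$.

By Lemma~\ref{lem:shatter} and averaging, there is a set $F$ of $2t$ rows for which
\[
\A=\{(i,x): x\text{ is good for }i,\text{ and }Z_{i,x}\text{ shatters }F\}
\]
has size at least $\frac\delta4Nq^k$. Apply Lemma~\ref{lem:teams} to obtain $P$ and the teams. Call the bidders in the teams \emph{participants}. For a participant $i$, write $x^i$ for his word and $Z_i$ for $Z_{i,x^i}$, and call the types $\lambda w_{(x^i,y)}$ with $y\in Z_i$ his \emph{candidates}.

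Give the other active bidders the type $\lambda w_*$, and give the retired bidders their fixed types. However we choose a candidate for each participant, the resulting profile passes through $u$ and continues to the same child $u'$.

\emph{Fixing the types.} Call a participant \emph{favored} if he has a candidate that receives a nonempty bundle in every profile through $u'$ in which he has that type. We can give all favored participants such candidates at the same time, so at most $Bm$ are favored. Hence some team has no favored member.

Since $Z_i$ shatters $F$ and $P\in\nbr(F)$, we can choose candidates as follows. A favored participant gets a vector $y$ that vanishes on $\nbr(F)$. Every other participant gets a vector $y$ that has $y_P=1$ and vanishes on the rest of $\nbr(F)$. Let $v$ be the resulting profile. Giving the bundles $x^i_P$ to a team with no favored member shows that $\OPT(v)\ge h\lambda$.

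\emph{Bounding the welfare.} The \emph{core} is the set of items that the participants' words select in the rows outside $F$. It has fewer than $k$ items. We claim that, in the outcome of $v$, every active bidder with positive value receives either $\dagger$ or more than $t/4$ items of the core.

This is clear for the type $\lambda w_*$. Suppose that a participant $i$ receives a bundle $S$ that has positive value and satisfies neither condition. If $P'\notin\nbr(F)$, then $x^i_{P'}$ contains more than $t/4$ items of the core, so it is not contained in $S$. It follows that $i$ is not favored, that $x^i_P\subseteq S$, and that $v_i(S)=\lambda$. In particular, $i$ pays at most $\lambda$.

Since $Z_i$ shatters $F$, it contains a vector $y'$ with $y'_P=2$. Put $\omega=(x^i,y')$, so that $w_\omega(S)=2$. The pattern $\omega$ lies in $\Omega_i$ and is not steady. So for some $j>\ell$, the type $\rho^jw_\omega$ reaches $u$ and sends a different message from the candidate $\lambda w_\omega$. By Lemma~\ref{lem:scaling}, this candidate has utility at least $2\lambda-\lambda>0$ for the outcome of $(\rho^jw_\omega,v_{-i})$. By Lemma~\ref{lem:contingent}, it has positive utility in every profile through $u'$ in which it is the type of $i$. So $i$ is favored after all. This contradiction proves the claim.

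At most $B$ bidders receive $\dagger$, and at most $Bk/(t/4)=4\kappa B$ receive more than $t/4$ items of the core. An active bidder has value at most $2\lambda$. The retired bidders together have value at most $2n\rho^{\ell-1}\le\lambda$. So the welfare is at most $2\lambda(4\kappa+1)B+\lambda\le9\kappa B\lambda$. Since $\OPT(v)\ge h\lambda$, this contradicts~\eqref{eq:assume}.
\end{proof}

The next lemma takes one step down the tree. It says that whenever we have to give up bidders or patterns, we gain a secured bidder.

\begin{lemma}\label{lem:step}
Consider a configuration at an internal node $u$ with level $\ell\le L-5$, in which $\mu(\Omega_i)>\delta$ for every active $i$. Then there is a configuration with level $\ell+3$ at a child of $u$, in which all secured bidders remain secured and one of the following holds.
\begin{enumerate}
\item[(a)] The active bidders and their sets $\Omega_i$ are unchanged.
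\item[(b)] At least one more bidder is secured, at most $N+Bm+1$ more bidders are retired, and each remaining set $\Omega_i$ loses measure at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Retired bidders keep their fixed types, and we move to a child that agrees with their messages. Every profile through that child passes through $u$, so secured bidders remain secured.

Suppose first that, for every active bidder $i$, the types $\rho^jw_\omega$ with $\omega\in\Omega_i$ and $j\ge\ell+2$ all send the same message. Following these messages gives case (a).

Otherwise let $i$ be an active bidder for whom this fails. Retire every restless or deviant bidder other than $i$, with the fixed type $\rho^\ell w_*$. By Lemmas~\ref{lem:deviant} and~\ref{lem:restless}, there are at most $N+Bm$ of them.

Let $i'\ne i$ be a calm bidder. He has a steady pattern, because $\mu(\Omega_{i'})>\delta$. Since he is not deviant, all of his steady patterns and all of his types $\rho^jw_*$ with $j\ge\ell+1$ send one common message. We follow this message, and we replace $\Omega_{i'}$ by its steady patterns together with $*$. This loses measure less than $\delta$.

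We have now fixed the messages of all bidders other than $i$. They are sent by a profile $v'_{-i}$ whose types reach $u$ and have level at most $\ell$: give each calm bidder a steady pattern at level $\ell$, and give each retired bidder his fixed type. By Lemma~\ref{lem:special}, against $v'_{-i}$ each type $\rho^jw_*$ with $j\ge\ell+1$ receives $\dagger$ and pays at most $2\rho^{\ell+1}$.

We claim that there are a type $a=\rho^{\ell+2}w_\omega$ with $\omega\in\Omega_i$ and a type $b$ reaching $u$, such that $a$ and $b$ send different messages and $a$ has positive utility for the outcome of $(b,v'_{-i})$. There are two cases.
\begin{itemize}
\item For some $\omega\in\Omega_i$ and $j>\ell+2$, the types $a=\rho^{\ell+2}w_\omega$ and $b=\rho^jw_\omega$ send different messages. By Lemma~\ref{lem:scaling}, applied to a bundle containing $\dagger$, the utility of $a$ for the outcome of $(b,v'_{-i})$ is at least $2\rho^{\ell+2}-2\rho^{\ell+1}>0$.
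\item Each pattern in $\Omega_i$ sends a single message at all levels $j\ge\ell+2$. By the choice of $i$, some $a=\rho^{\ell+2}w_\omega$ sends a different message from $b=\rho^{\ell+2}w_*$. The type $b$ receives $\dagger$, so the same bound holds.
\end{itemize}
Retire $i$ with the fixed type $a$, and follow the message of $a$. By Lemma~\ref{lem:contingent}, bidder $i$ is secured at the resulting child. All fixed types have level less than $\ell+3$, so this gives case (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:public}]
Start at the root with $\ell=1$, with all bidders active and with every $\Omega_i$ equal to the set of all patterns. Apply Lemma~\ref{lem:step} repeatedly.

No configuration has more than $Bm$ secured bidders, so case (b) occurs at most $Bm$ times. Hence every active bidder always has $\mu(\Omega_i)\ge1-Bm\delta=3/4>\delta$. The tree has depth at most $C$, so at an internal node the level is at most $3(C-1)+1\le L-5$. The hypotheses of the lemma therefore hold until we arrive at a leaf.

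At the leaf, the number of active bidders is at least $n-Bm(N+Bm+1)>Bm$. So some active bidder $i$ receives the empty bundle there. Give him the type $\rho^{\ell+1}w_*$, give the other active bidders the type $\rho^\ell w_*$, and give the retired bidders their fixed types. This profile ends at the leaf, yet by Lemma~\ref{lem:special} bidder $i$ must receive $\dagger$. This contradiction shows that~\eqref{eq:assume} is false.
\end{proof}

We remark that the proof uses $3C+4$ levels, so its values are integers with $O(C\log(C+Bm))$ binary digits. They are short only in floating-point form. Attempt Two suggests that the number of scales has to grow with $B$, but we do not know how many are needed.

\appendix

\section{A Matching Blackboard Mechanism}\label{app:mir}

This appendix checks that the mechanism of Qiu and Weinberg keeps its guarantee for every supply. We use the following lemma from~\cite[Section~3]{QW24}. For every integer $\gamma\ge\log m$, there is a list of $2^{O(\gamma)}$ partitions of $M$ into $\gamma$ parts such that, for every set $X$ of at most $\gamma$ items, some partition in the list has at most one item of $X$ in each part.

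\begin{theorem}\label{thm:mir}
For every $B\ge1$ and every integer $\gamma$ with $\log m\le\gamma\le\sqrt m$, there is a DSIC blackboard mechanism with ratio $6m/\gamma$ and communication cost $n\,2^{O(\gamma)}$.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the family of all unions of parts of a single partition in the list. It has $2^{O(\gamma)}$ members, including $\emptyset$ and $M$. All bidders simultaneously report their values for the members of $\mathcal C$. The mechanism maximizes the reported welfare over the allocations that use only bundles from $\mathcal C$, and it charges VCG payments. There is only one round, so the mechanism is DSIC.

Fix an optimal allocation. At most $2Bm/\gamma$ of its bundles have more than $\gamma/2$ items. Giving $M$ to the best $B$ of their owners, or to all of them if there are fewer, recovers at least a $\gamma/(2m)$ fraction of their welfare.

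Now place the other nonempty bundles into classes, one at a time, so that each class consists of pairwise disjoint bundles of total size at most $\gamma$. Open a new class only when the bundle fits in no existing one. At that moment, each existing class either has total size greater than $\gamma/2$ or meets the bundle. There are at most $2Bm/\gamma$ classes of the first kind and at most $B\gamma/2$ of the second. So we open at most $2Bm/\gamma+B\gamma/2+1\le4Bm/\gamma$ classes in all.

For any one class, some partition in the list separates all of its items. Its bundles can therefore be enlarged to disjoint members of $\mathcal C$, which use one copy of each item. Serving the best $B$ classes, or all of them if there are fewer, recovers at least a $\gamma/(4m)$ fraction of the welfare of the small bundles. Thus $\OPT$ is at most $2m/\gamma+4m/\gamma$ times the welfare of the mechanism.
\end{proof}

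\end{document}
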